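\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\AND}{\textup{\texttt{and}}}
\newcommand{\OR}{\textup{\texttt{or}}}
\newcommand{\NOT}{\textup{\texttt{not}}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Pos}{\operatorname{pos}}
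\newcommand{\Neg}{\operatorname{neg}}

\title{On the inapproximability of hazard-free and monotone circuit complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Making a circuit hazard-free can increase its size exponentially. We show that, under standard worst-case assumptions, the necessary size cannot be estimated efficiently, even very roughly.

Our first main result concerns a list of $N$ input transitions during which the output has to remain stable. Huffman's construction meets such a list with one term per entry. We prove that this is essentially the best guarantee an efficient algorithm can give: it is NP-hard, under randomized reductions, to distinguish lists that are met by $N^{\varepsilon}$ gates from lists that require $N^{1-\varepsilon}$ gates. It follows that learning monotone formulas by monotone circuits is NP-hard. Previously, a quasipolynomial time lower bound was known under the randomized exponential time hypothesis.

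Our second main result concerns complete truth tables. For every constant $C$, given the truth table of a monotone function and a circuit of size $s$ for it, it is NP-hard under deterministic quasipolynomial-time reductions to decide whether the function has a monotone formula of size $s$ or whether every hazard-free circuit for it has more than $s^C$ gates. Hence, unless NP has quasipolynomial-time algorithms, no efficiently computable measure is polynomially related to hazard-free or monotone circuit size.
\end{abstract}

\section{Introduction}

This paper is about finding small circuits that are free of \emph{hazards}. A circuit has a hazard if its output can be unstable although the stable inputs already determine it. Removing hazards has been a task of logic synthesis since Huffman \cite{Huf57}, who showed that adding enough terms to a two-level circuit always succeeds. Ikenmeyer, Komarath, Lenzen, Lysikov, Mokhov and Sreenivasaiah \cite{IKL19} proved that for some functions an exponential cost is unavoidable, at any depth. A designer, however, is handed one particular specification and needs to know whether this one is cheap or expensive.

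\subsection{Hazards and Specifications}

Let $\IB=\{0,1\}$ and $\IT=\{0,\mfu,1\}$, where $\mfu$ stands for an unstable value. Circuits consist of $\AND$- and $\OR$-gates of fan-in two and $\NOT$-gates, and may use constants. On $\IT$ they follow Kleene's logic: $\AND$ and $\OR$ are the minimum and the maximum in the order $0<\mfu<1$, and $\NOT$ exchanges $0$ and $1$ and fixes $\mfu$. A \emph{resolution} of $x\in\IT^n$ replaces each $\mfu$ by a bit. A circuit has a \emph{hazard} at $x$ if it outputs $\mfu$ on $x$ but takes the same value on all resolutions of $x$. It is \emph{monotone} if it has no $\NOT$-gates. We write $L_\mfu(f)$ and $L_+(f)$ for the least number of gates in a hazard-free and in a monotone circuit for $f$.

\begin{theorem}[\cite{IKL19}]\label{thm:ikl}
Monotone circuits have no hazards, and $L_\mfu(f)=L_+(f)$ for every monotone function $f$.
\end{theorem}

In practice one often protects only the input transitions that can actually occur \cite{ND95}. For static hazards this leads to the following notion.

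\begin{definition}[List specification]
A \emph{list} consists of $N$ pairs $(x,b)\in\IT^n\times\IB$. A circuit \emph{meets} the list if it outputs $b$ on $x$ for each of these pairs.
\end{definition}

A list can be met iff no entry with $b=1$ shares a resolution with an entry with $b=0$. In that case Huffman's method meets it with $O(Nn)$ gates: take, for each entry with $b=1$, the conjunction of its stable literals, and form the disjunction of these terms. The other standard way to specify a function is its complete truth table. For both kinds of specification we ask:
\begin{center}
Can one tell, even roughly, how large the smallest hazard-free implementation is?
\end{center}

\subsection{Our Contribution}

\paragraph*{Optimal hardness for lists.}
Our first main result says that no efficient algorithm can guarantee a substantial improvement on Huffman's method, even when an extremely small solution exists.

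\begin{theorem}\label{thm:lists}
For every $\varepsilon>0$ there is a randomized polynomial-time algorithm that maps a 3-CNF $\varphi$ to a list with $N$ entries on $n\le N^\varepsilon$ variables such that, with probability $1-o(1)$:
\begin{itemize}
\item if $\varphi$ is satisfiable, a monotone formula with at most $N^{\varepsilon}$ gates meets the list;
\item if $\varphi$ is unsatisfiable, every circuit that meets the list has at least $N^{1-\varepsilon}$ gates.
\end{itemize}
The same holds for lists of Boolean inputs if only monotone circuits are allowed.
\end{theorem}

The construction also rules out learning with monotone hypotheses. A \emph{monotone learner} receives examples from an arbitrary distribution, labeled by an unknown monotone formula with at most $s$ gates and variables. With probability $2/3$ it must output a monotone circuit, of any size, whose error is at most $1/3$.

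\begin{corollary}\label{cor:learning}
Unless $\NP\subseteq\mathrm{BPP}$, no monotone learner runs in time polynomial in $s$. Under the randomized exponential time hypothesis (rETH), there is $c>0$ such that none runs in time $2^{2^{c\sqrt{\log s}}}$.
\end{corollary}

The best previous worst-case bounds for these two problems are $N^{\Omega(\log N)}$ and $s^{\Omega(\log s)}$, both under rETH \cite{CRGS26}.

\paragraph*{Hardness for truth tables.}
A list leaves most values of the function open, and one might blame this freedom for the hardness. Our second main result applies when every value is prescribed, the algorithm has time polynomial in $2^n$, and a small ordinary circuit is supplied as well.

\begin{theorem}\label{thm:tables}
For every integer $C\geq 1$ there is a deterministic algorithm that, given a 3-CNF $\varphi$ of size $m$, runs in time $2^{(\log m)^{O(1)}}$ and outputs a number $s$, the truth table of a monotone function $f$, and a Boolean circuit for $f$ with at most $s$ gates, such that:
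\begin{itemize}
\item if $\varphi$ is satisfiable, $f$ has a monotone formula of depth at most $\log s$, and hence $L_\mfu(f)\le s$;
\item if $\varphi$ is unsatisfiable, $L_\mfu(f)=L_+(f)>s^C$.
\end{itemize}
\end{theorem}

So it is hard to tell whether the hazards of a given circuit can be removed within the same size bound or only at the price of an arbitrarily large polynomial blow-up. Since a circuit of depth $D$ has fewer than $2^D$ gates, the following is immediate.

\begin{corollary}
Unless every problem in $\NP$ can be solved in quasipolynomial time, no quasipolynomial-time algorithm, given the truth table of $f$, computes a number between $L_\mfu(f)$ and $L_\mfu(f)^{C}$ for any constant $C$. The same holds for hazard-free formula size, and hazard-free depth cannot be approximated within any constant factor. All three statements hold for monotone complexity as well.
\end{corollary}

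\paragraph*{Ingredients and limitations.}
In both proofs an NP witness becomes a small monotone formula, and the absence of a witness becomes an unconditional monotone circuit lower bound. Theorem~\ref{thm:lists} starts from the classical hardness of the minimum distance problem. Theorem~\ref{thm:tables} starts from the hardness of $4$-to-$1$ games with perfect completeness, which is a recent preprint result \cite{FMW26,OAI26}. Its reduction takes quasipolynomial time, and we do not obtain a polynomial-time reduction for truth tables.

\section{Related work}

After \cite{IKL19}, hazard-free complexity was studied by Jukna \cite{Juk21} for circuits and in \cite{IKS23,LS24} for formulas. The algorithmic results in \cite{IKL19,KS20} concern the detection of hazards in a given circuit. Exact two-level minimization for specified transitions is the subject of \cite{ND95}.

Minimization from truth tables is NP-hard for DNFs \cite{Mas79}. Under randomized reductions it is NP-hard for multi-output circuits \cite{ILO20}, for partial functions \cite{Hir22}, and, with quasipolynomial time, for constant-depth formulas \cite{Ila20}. For general formulas it is hard under the exponential time hypothesis \cite{Ila21}. None of these gives a gap like $s$ versus $s^C$. Such gaps are known for consistent automata \cite{PW93}, and strong gaps are known for consistent DNFs \cite{ABF08}. For circuits, large gaps follow from pseudorandom functions \cite{RR97,KC00}, and slice functions \cite{Ber82} carry them over to monotone circuits. That route needs cryptographic assumptions, and its hard instances have no small ordinary circuits.

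The closest work is by Cavalar, de Rezende, Gray and Santhanam \cite{CRGS26}. They combine the non-automatability of resolution with a lifting theorem and obtain the factor $N^{1-\varepsilon}$ for monotone circuits consistent with labeled examples, as well as hardness of monotone learning. Their reductions take time about $2^{\sqrt m}$, which is why they need rETH and obtain quasipolynomial bounds. They do not treat complete truth tables, and they point to that case as a significant goal.

Our lower bounds use several known tools. Section~\ref{sec:lists} follows Razborov's approximation method \cite{Raz85} with robust sunflowers \cite{CKR22}. Using a light codeword as a key is reminiscent of Alekhnovich's cryptosystem \cite{Ale03} and of witness encryption from the minimum distance problem \cite{BIOW20}. Section~\ref{sec:tables} uses cliques and colorings \cite{Raz85,AB87}, density-restoring partitions \cite{GPW20}, and the pattern of dag-like lifting with sunflowers \cite{GGKS20,LMM22}. The main new steps are a sunflower lemma for random cosets (Lemma~\ref{lem:sunflower}), a total function that does not depend on the witness although its small formula does (Lemma~\ref{lem:classes}), and the extraction of prover strategies from the gates of a monotone circuit (Lemma~\ref{lem:match}).

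\section{Definitions}

Logarithms are binary. The \emph{nodes} of a circuit are its gates together with the variables and constants it uses, so a circuit with $G$ gates needs at most $3G+1$ nodes.

Lists of Boolean inputs translate into ternary lists as follows. In an entry $(x,1)$ replace every $0$ of $x$ by $\mfu$, and in an entry $(y,0)$ replace every $1$ of $y$ by $\mfu$. The next lemma is a version of Theorem~\ref{thm:ikl} for lists, proved as in \cite{Juk21}.

\begin{lemma}\label{lem:ternary}
A monotone circuit that meets the Boolean list meets the ternary list. If some circuit with $G$ gates meets the ternary list, then a monotone circuit with at most $2G$ gates meets the Boolean list.
\end{lemma}
\begin{proof}
The first claim holds because monotone circuits have no hazards. De Morgan's laws are valid on $\IT$, so for the second claim we can write the circuit as $H(x,\NOT\,x)$ with $H$ monotone and of size at most $2G$. Rounding all $\mfu$'s down, or all of them up, commutes with minimum and maximum. Rounding down gives $H(x,0)=1$ for each Boolean entry $(x,1)$. Rounding up gives $H(y,0)\le H(y,1)=0$ for each Boolean entry $(y,0)$. Thus $H(\cdot,0)$ meets the Boolean list.
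\end{proof}

Consider a finite set of \emph{cells} and a set of $c\ge2$ \emph{colors}. A \emph{pattern} assigns colors to some of the cells. We view it as a set of (cell, color) pairs. A random set $F$ is \emph{$\kappa$-spread} if $\Pr[T\subseteq F]\le\kappa^{-|T|}$ for every set $T$.

The spread lemma \cite{ALWZ21,Rao20,BCW21,Bel23} states that there is an absolute constant $B$ with the following property. Let $p,\theta\in(0,\frac12]$, and let $F$ be $\kappa$-spread with $|F|\le\ell$ and $\kappa\ge B\log(2\ell/\theta)/p$. Then a set that includes each element independently with probability $p$ contains a member of the support of $F$ with probability greater than $1-\theta$. We need it for colorings.

\begin{lemma}\label{lem:spread}
Let $F$ be a $\kappa$-spread random pattern with $|F|\le\ell$ and $\kappa\ge Bc\log(2\ell/\theta)$. A uniformly random coloring of all cells extends a pattern in the support of $F$ with probability greater than $1-\theta$.
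\end{lemma}
\begin{proof}
Apply the spread lemma to the (cell, color) pairs with $p=1/c$. Then switch the cells, one at a time, to receiving exactly one uniform color. Fix the outcome on all other cells, and suppose it contains no pattern of the support yet. A pattern uses a cell at most once, so there is a set $A$ of colors such that we succeed iff the cell receives a color from $A$. The switch changes the success probability from $1-(1-1/c)^{|A|}$ to $|A|/c$, which is not smaller.
\end{proof}

\section{Hardness for lists}\label{sec:lists}

In this section we prove Theorem~\ref{thm:lists} and Corollary~\ref{cor:learning}. We reduce from the following problem.

\begin{theorem}[\cite{CW12,AK14}, see also \cite{DMS03}]\label{thm:mdp}
For every constant $g$ there is a polynomial-time reduction from 3SAT to pairs $(\cC,k)$, where $\cC\subseteq\IF_2^M$ is a linear code and $1\le k\le M$, with the following property. For satisfiable formulas, $\cC$ contains a nonzero word of weight at most $k$. For unsatisfiable formulas, all nonzero words of $\cC$ have weight at least $gk$.
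\end{theorem}

By appending zero coordinates we may assume that $M$ is as large as needed.

\subsection{A distribution of examples}

Take a table with $M^4$ \emph{blocks}. Each block has $M$ \emph{rows} and each row has $M^3$ cells, so there are $Z=M^8$ cells. The colors are the words in $\IF_2^M$. There is one Boolean variable for each cell, position $r\in[M]$ and bit $e$, which makes $n=2M^9$ variables. A pattern $T$ defines the input $\langle T\rangle$, in which this variable is $1$ iff $T$ gives the cell a word whose $r$-th bit is $e$. A \emph{term} is a pattern with at most one cell in each row.

A \emph{positive example} is $\langle P\rangle$ for the following random term $P$. Choose one cell in each row uniformly. Fill the chosen cells with uniform words, subject to the words of each block summing to zero.

A \emph{negative example} is $\langle\Gamma\rangle$ for the following random coloring $\Gamma$ of all cells. Fix a dyadic rational $q$ with $O(\log M)$ digits and $M^{-2}\le q^k\le M^{-1}$. All the choices below are independent.
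\begin{itemize}
\item For each block choose $E\subseteq[M]$ by omitting each position with probability $q$, and let $U=\cC^\perp+\IF_2^E$, where $\IF_2^E$ is the space of words supported on $E$.
\item For each row choose a uniform \emph{base word} $a\in\IF_2^M$.
\item Fill each cell with a uniform word from $a+U$, for the $a$ of its row and the $U$ of its block.
\end{itemize}
Note that a word is orthogonal to $U$ iff it lies in $\cC$ and its support avoids $E$. Let $\mathcal D$ output a positive example with label $1$ or a negative example with label $0$, each with probability $\frac12$. It can be sampled in polynomial time.

\begin{proposition}\label{prop:examples}
Let $M$ be sufficiently large, let $100\le g\le M$, and put $w=\lfloor g/100\rfloor$.
\begin{enumerate}
\item[(a)] If $\cC$ has a nonzero word of weight at most $k$, then some monotone formula with at most $M^{12}$ gates has error at most $e^{-M^2/2}$ on $\mathcal D$.
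\item[(b)] If all nonzero words of $\cC$ have weight at least $gk$, then every monotone circuit with at most $M^w$ nodes has error at least $\frac12-\frac2M$ on $\mathcal D$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (a)]
Let $\lambda$ be the light codeword. Suppose $j$ bits are given by pairs of variables, one for each value. Then each value of their parity has a monotone formula of size $O(j^2)$, obtained by halving. Hence for each cell and bit $e$, a monotone formula of size $O(M^2)$ expresses that the cell holds a word $\beta$ with $\lambda\cdot\beta=e$. It evaluates to $0$ on an empty cell.

For each row and each $e$, take the disjunction of these formulas over the cells of the row. For each block, feed the resulting $M$ pairs into the formula for even parity. Let $\Phi$ be the conjunction over all blocks. It has size $O(M^{11})$ and accepts every positive example.

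In a negative example, suppose the set $E$ of some block avoids the support of $\lambda$. Then all words in a row with base word $a$ have inner product $\lambda\cdot a$ with $\lambda$, and these $M$ bits have odd parity with probability $\frac12$. So the blocks reject independently, each with probability at least $q^k/2\ge1/(2M^2)$. The probability that none rejects is at most $e^{-M^2/2}$.
\end{proof}

\subsection{Sunflowers in random cosets}

From now on we assume the hypothesis of (b). A fixed nonzero word is then orthogonal to the space $U$ of a block with probability at most $\eta:=M^{-g}$. Put $\kappa=M^2$ and $\theta=M^{-18w}$.

Every term $T$ satisfies $\Pr[T\subseteq\Gamma]=2^{-M|T|}$, even conditioned on the sets $E$. For a family $\cF$ of terms of size $j$ define its \emph{weight} as $\wt(\cF)=|\cF|\,2^{-Mj}$, and put $\cF_T=\{F\setminus T: T\subseteq F\in\cF\}$.

Let $\Xi$ denote the choice of all sets $E$ and all base words, and put $\wt_\Xi(\cF)=\sum_{F\in\cF}\Pr[F\subseteq\Gamma\mid\Xi]$. The terms on any one set of cells contribute at most $1$ to this sum, so $\wt_\Xi(\cF)\le Z^j$.

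\begin{lemma}\label{lem:variance}
If $\cH$ is a family of terms of size $j$, then $\Pr[\,|\wt_\Xi(\cH)-\wt(\cH)|>1\,]\le Z^{2j}\eta$.
\end{lemma}
\begin{proof}
The terms of $\cH$ on a fixed set of $j$ cells form a subset $A$ of $(\IF_2^M)^j$. Their contribution to $\wt_\Xi(\cH)$ is the average of $1_A$ over a coset $\vec a+\vec U$, where $\vec a$ is uniform and $\vec U$ is the product of the spaces of the $j$ cells. This average equals
\[
\sum_{\vec\lambda\perp\vec U}\widehat{1_A}(\vec\lambda)\,(-1)^{\vec\lambda\cdot\vec a}.
\]
Its mean is $\widehat{1_A}(0)$, the contribution to $\wt(\cH)$. Its variance is $\sum_{\vec\lambda\ne0}\widehat{1_A}(\vec\lambda)^2\Pr[\vec\lambda\perp\vec U]\le\eta$, by Parseval's identity. There are at most $Z^j$ sets of cells, so $\wt_\Xi(\cH)$ has standard deviation at most $Z^j\sqrt\eta$. Chebyshev's inequality gives the claim.
\end{proof}

\begin{lemma}\label{lem:sunflower}
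Let $\cF$ be a family of terms of size $j$, where $1\le j\le2w$, and suppose $\wt(\cF)>\kappa^j$. Then there is a proper subterm $T_0$ of a member of $\cF$ such that
\[
\Pr[\Gamma\text{ extends no member of }\cF\mid T_0\subseteq\Gamma]\le\theta.
\]
\end{lemma}
\begin{proof}
Choose $T_0$ maximal with $\wt(\cF_{T_0})>\kappa^{j-|T_0|}$, and put $\cG=\cF_{T_0}$ and $h=j-|T_0|$. Then $h\ge1$, $\wt(\cG)>\kappa^h$, and $\wt(\cG_T)\le\kappa^{h-|T|}$ for nonempty $T$. The members of $\cG$ avoid the rows of $T_0$, and the event $T_0\subseteq\Gamma$ is independent of the contents of all other rows. So it suffices to show that $\Gamma$ extends a member of $\cG$ with probability at least $1-\theta$.

Given $\Xi$, call a nonempty term $T$ of size at most $h$ \emph{heavy} if $\wt_\Xi(\cG_T)>2\kappa^{h-|T|}$. By Lemma~\ref{lem:variance} this has probability at most $Z^{2h}\eta$. Let $\cG'$ consist of the members of $\cG$ that have no heavy subterm. Then
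\[
\wt_\Xi(\cG\setminus\cG')\le\sum_{T\text{ heavy}}\Pr[T\subseteq\Gamma\mid\Xi]\cdot Z^{h-|T|}.
\]
Once the sets $E$ are fixed, $\Pr[T\subseteq\Gamma\mid\Xi]$ depends only on the base words in the rows of $T$ and has mean $2^{-M|T|}$. Heaviness of $T$ depends only on the other base words. There are at most $Z^i2^{Mi}$ terms of size $i$, so the right-hand side has expectation at most $hZ^{3h}\eta\le Z^{4h}\eta$. By Markov's inequality and Lemma~\ref{lem:variance}, we have
\[
\wt_\Xi(\cG')\ge\kappa^h-2\ge\kappa^h/2
\]
except with probability $2Z^{8w}\eta\le2M^{-36w}\le\theta/2$.

Fix such a $\Xi$. Generate the word of each cell as $a+\Pi(\gamma)$, where $\Pi$ is a linear projection onto $U$ and $\gamma\in\IF_2^M$ is a fresh uniform color. Let $\cG''$ be the set of patterns of colors $\gamma$ that generate a member of $\cG'$. It has $2^{Mh}\wt_\Xi(\cG')\ge(2^M\kappa)^h/2$ members. A pattern of size $i\ge1$ lies in none of them if it generates a heavy term, and in at most $2(2^M\kappa)^{h-i}$ of them otherwise. Hence a uniform member of $\cG''$ is $(2^M\kappa/4)$-spread.

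Since $\kappa/4\ge B\log(8w/\theta)$ for large $M$, Lemma~\ref{lem:spread} with $c=2^M$ shows that $\Gamma$ extends a member of $\cG'$ except with probability $\theta/2$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:examples}(b)]
We assign to each node, in topological order, a family of terms of size at most $w$. A family \emph{accepts} $P$ or $\Gamma$ if one of its members is contained in it. We begin with a preliminary family.
\begin{itemize}
\item A variable gets all one-cell terms that set it to $1$. The constants $0$ and $1$ get $\emptyset$ and $\{\emptyset\}$.
\item An $\OR$-gate gets the union of the families of its inputs.
\item An $\AND$-gate gets all unions of one member from each input family that are again terms.
\end{itemize}
On positive examples these rules are exact. On negative examples they can only turn acceptance into rejection. We then modify the family in two steps.

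First, suppose that for some $j\ge1$ the members of size $j$ have weight above $\kappa^j$. Add the term $T_0$ of Lemma~\ref{lem:sunflower} and remove all its proper supersets. Repeat this as long as possible. No positive example is lost, and a negative example becomes accepted with probability at most $2^{-M|T_0|}\theta$ in each round. No proper superset of $T_0$ ever returns, so each $T_0$ is used at most once. The total error at the node is therefore at most $\sum_{i<2w}Z^i\theta\le M^{-2w}$.

Second, delete all members of size greater than $w$. Any $2w<M$ words of a positive example are independent and uniform, so $\Pr[T\subseteq P]=(M^32^M)^{-|T|}$ for $|T|\le 2w$. The members of size $j\geq1$ thus accept $P$ with probability at most $\kappa^j/M^{3j}=M^{-j}$, and the deletion loses at most a $2M^{-w-1}$ fraction of the positive examples.

Now sum the errors over the at most $M^w$ nodes. If the family of the output contains the empty term, the circuit accepts a negative example with probability at least $1-M^{-w}$. Otherwise it accepts a positive example with probability at most $\sum_{j\ge1}M^{-j}+2/M\le4/M$. In both cases its error on $\mathcal D$ is at least $\frac12-\frac2M$.
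\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lists}]
Apply Theorem~\ref{thm:mdp} with $g=100w$ for a constant $w$, and draw $N=M^{w+1}$ samples from $\mathcal D$. If $\varphi$ is satisfiable, the formula from Proposition~\ref{prop:examples}(a) meets this Boolean list with probability $1-o(1)$. Otherwise each of the $2^{O(M^w\log M)}$ monotone circuits with at most $M^w$ nodes meets it with probability at most $(2/3)^N$, so with probability $1-o(1)$ none does.

By Lemma~\ref{lem:ternary}, the ternary list is met by $M^{12}$ gates in the first case and needs at least $(M^w-1)/6$ gates in the second. Choose $w$ large in terms of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:learning}]
Suppose a learner for $s=M^{12}$ runs in time $T\le M^w$. Run it on samples from $\mathcal D$ for $T$ steps, and estimate the error of its output on fresh samples. In case (a), all labels it sees agree with $\Phi$ except with probability $Te^{-M^2/2}=o(1)$, so it succeeds with probability $\frac23-o(1)$. In case (b), its output has error at least $\frac12-\frac2M$. This distinguishes the two cases.

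If $T$ is polynomial, a constant $g$ suffices. For the second claim, let $\varphi$ have size $m$. Apply Theorem~\ref{thm:mdp} with gap $2$ and take the $\lceil\frac12\log m\rceil$-th tensor power of the code. Length and minimum distance are multiplicative, so $M=2^{O(\log^2m)}$ and $g\ge\sqrt m$. For small $c$ and large $m$ we get $T\le2^{m^{1/4}}\le M^w$. This decides 3SAT in randomized time $2^{O(m^{1/4})}$, contradicting rETH.
\end{proof}

\section{Hardness for truth tables}\label{sec:tables}

In this section we prove Theorem~\ref{thm:tables}. The function will ask for a $d$-clique whose vertices are equivalence classes. A satisfying labeling of a two-prover game gives short names to these classes, and with short names the clique can be found by exhaustive search. Conversely, every small monotone circuit for the function yields good strategies for the repeated game.

\subsection{Games}

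A \emph{game} $G$ is a bipartite multigraph $(U,V,E)$ without isolated vertices in which each edge $e$ carries a map $\pi_e\colon\Sigma\to\Sigma'$. It is \emph{$D$-to-$1$} if all preimages $\pi_e^{-1}(\ell')$ have size at most $D$. A labeling $\sigma$ maps $U$ to $\Sigma$ and $V$ to $\Sigma'$, and it satisfies the edge $e$ between $u$ and $v$ if $\pi_e(\sigma(u))=\sigma(v)$. The value $\val(G)$ is the largest fraction of edges satisfied by a labeling. In $G^{\otimes t}$, vertices, edges and labels are $t$-tuples, and the maps act coordinatewise.

\begin{theorem}[\cite{FMW26}; for $2$-to-$1$ games \cite{OAI26}]\label{thm:games}
For every $\delta>0$ there is a polynomial-time reduction from 3SAT to $4$-to-$1$ games with alphabets of constant size that maps satisfiable formulas to games of value $1$ and unsatisfiable formulas to games of value at most $\delta$.
\end{theorem}

\begin{theorem}[{\cite{DS14}}]\label{thm:repetition}
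If $\val(G)\le\delta$, then $\val(G^{\otimes t})\le(4\delta)^{t/4}$.
\end{theorem}

Fix a positive integer $b$, to be chosen at the end, and put $\delta=2^{-500b}$. Let $G_0$ be the game that Theorem~\ref{thm:games} produces from $\varphi$. By Appendix~\ref{app:degree} we may assume that its degrees are bounded by a constant depending on $b$. We can then test in polynomial time whether each complete bipartite subgraph of $G_0$ is satisfiable. If the test fails, $\varphi$ is unsatisfiable, and the reduction outputs a fixed instance with a circuit of size $s$ and $L_+(f)>s^C$. Such an instance exists by \cite{Tar88}. From now on we assume that the test succeeds.

Let $d=2^t$ be the least power of two that is at least the logarithm of the number of edges of $G_0$ and at least a sufficiently large constant depending on $b$. Let $G=G_0^{\otimes t}$, and let $U,V,E,\Sigma,\Sigma'$ refer to $G$. This game is $d^2$-to-$1$ and $|E|\le d^d$. Its alphabets and its maximum degree $\Delta$ have size $d^{O_b(1)}$. Its complete bipartite subgraphs are satisfiable, because they project to complete bipartite subgraphs of $G_0$.

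Write $u\sim v$ if $u$ and $v$ are adjacent. In that case let $\pi_{uv}(\ell)$ be the common value of $\pi_e(\ell)$ over the edges $e$ between them, and leave it undefined if these values differ. We need two encodings of the graph.
\begin{itemize}
\item \emph{Types.} Greedily assign to each adjacent pair a type $\tau(uv)\in[2\Delta^2]$, so that two distinct pairs get different types whenever they share a vertex or are joined by an edge. Then for $u\sim v$, the only type that occurs both at $u$ and at $v$ is $\tau(uv)$.
\item \emph{Addresses.} Choose sets $A_u\subseteq[R]$, with $R=d^{O_b(1)}$, such that none is covered by $\Delta$ others. As in \cite{KS64}, take the graphs of distinct polynomials of degree less than $td$ over a prime field with slightly more than $\Delta td$ elements. Put $A_v=\bigcup_{u\sim v}A_u$. Then $A_u\subseteq A_v$ iff $u\sim v$.
\end{itemize}

\subsection{The function}

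Put $K=d^7$ and $Q=d^{6+8b}$. We call the elements of $[K]$ \emph{pointers} and those of $[Q]$ \emph{terminals}. For each \emph{coordinate} $i\in[d]$ there are variables $a^i_r$ for $r\in[R]$, and variables $x^i_{\tau,P,\ell,p}$ for each type $\tau$, terminal $P$, label $\ell\in\Sigma$ and pointer $p$. For $i<j$ and terminals $P,P'$ there is a variable $y_{ij}(P,P')$. In total these are $n=d^{O_b(1)}$ variables.

Fix an input and a coordinate $i$, which we omit from the notation. Let $A=\{r:a_r=1\}$.
\begin{itemize}
\item A vertex $u\in U$ is \emph{active} if $A_u\subseteq A$, and $v\in V$ is \emph{active} if $A\subseteq A_v$. Active vertices on opposite sides are adjacent.
\item $\mathrm{link}(P,u,\ell,p)$ holds if $u$ is active and $x_{\tau(uv),P,\ell,p}=1$ for all $v\sim u$.
\item A terminal $P$ is \emph{valid} if there is $u$ such that for every $\ell\in\Sigma$ some $p$ satisfies $\mathrm{link}(P,u,\ell,p)$.
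\item For $v\in V$, the graph $H_v$ has vertex set $[Q]\sqcup(\Sigma'\times[K])$. It joins $P$ to $(\pi_{uv}(\ell),p)$ whenever $u\sim v$, $\pi_{uv}(\ell)$ is defined, and $x_{\tau(uv),P,\ell,p}=1$.
\item $P\approx P'$ holds if $P$ and $P'$ are connected in $H_v$ for every active $v$.
\end{itemize}
The relation $\approx$ is an equivalence relation on terminals. Call a class \emph{valid} if it contains a valid terminal. Raising input bits can only activate vertices of $U$ and deactivate vertices of $V$, so links, validity and $\approx$ are all monotone in the input.

\begin{definition}
Let $f=1$ iff there are valid classes $C_1,\dots,C_d$, one in each coordinate, such that for all $i<j$ some $P\in C_i$ and $P'\in C_j$ satisfy $y_{ij}(P,P')=1$.
\end{definition}

This is a total monotone function, and its definition does not refer to any labeling.

\subsection{Upper bounds}

For a labeling $\sigma$ of $G$, a coordinate $i$ and a pointer $p$, let $M^\sigma_{i,p}$ be the set of valid terminals $P$ such that $\mathrm{link}(P,u,\sigma(u),p)$ holds for some $u$.

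\begin{lemma}\label{lem:classes}
Suppose $\sigma$ satisfies all edges between the active vertices of coordinate $i$. Then the $K$ sets $M^\sigma_{i,p}$ cover the valid terminals, and each of them lies within one class.
\end{lemma}
\begin{proof}
For the first claim take $\ell=\sigma(u)$ in the definition of validity. For the second, let $P\in M^\sigma_{i,p}$ be witnessed by $u$, and let $v$ be active. Then $u\sim v$ and $\pi_{uv}(\sigma(u))=\sigma(v)$, so $H_v$ joins $P$ to $(\sigma(v),p)$. This vertex is the same for all $P\in M^\sigma_{i,p}$.
\end{proof}

\begin{proposition}\label{prop:upper}
There is a positive integer $a$, independent of $b$, such that the following holds for $s=d^{ad}$. A Boolean circuit for $f$ with at most $s$ gates can be constructed in time $s^{O(1)}$. If $\val(G_0)=1$, then $f$ has a monotone formula of depth at most $\log s$.
\end{proposition}
\begin{proof}
On any input, the active vertices of a coordinate span a complete bipartite subgraph, possibly with an empty side. Some labeling satisfies it, so by Lemma~\ref{lem:classes} there are at most $K$ valid classes. A Boolean circuit can compute these classes and try all $K^d$ combinations. This takes $K^d\,(|E|\,d^{O_b(1)})^{O(1)}$ gates, which is $d^{O(d)}$ with an absolute constant once $d$ is large.

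If $\val(G_0)=1$, one labeling $\sigma$ of $G$ works for all inputs. By Lemma~\ref{lem:classes}, each valid class contains a nonempty set $M^\sigma_{i,p}$, and each such set determines a valid class. Hence
\[
f=\bigvee_{p_1,\dots,p_d}\ \bigwedge_{i<j}\ \bigvee_{P_0,P,P_0',P'}
[P_0\in M^\sigma_{i,p_i}]\wedge[P_0\approx_i P]\wedge[P_0'\in M^\sigma_{j,p_j}]\wedge[P_0'\approx_j P']\wedge y_{ij}(P,P').
\]
Each bracket has monotone depth $O(\log|E|)+O_b(\log^2d)$, where connectivity in $H_v$ is computed by repeated squaring. The outer disjunction has depth $7d\log d$. So for large $d$ the total depth is $O(d\log d)$, again with an absolute constant.
\end{proof}

\subsection{Test inputs}

The \emph{slots} of coordinate $i$ are $(i,\star)$, with range $[Q]$, and $(i,\ell)$ for $\ell\in\Sigma$, with range $[K]$. A \emph{choice} $\omega$ gives each slot a value in its range. For $\vec u\in U^d$, the input $\Pos(\vec u,\omega)$ sets exactly the following variables to $1$:
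\begin{itemize}
\item $a^i_r$ for $r\in A_{u_i}$;
\item $x^i_{\tau(u_iv),\,\omega(i,\star),\,\ell,\,\omega(i,\ell)}$ for $v\sim u_i$ and $\ell\in\Sigma$;
\item $y_{ij}(\omega(i,\star),\omega(j,\star))$ for $i<j$.
\end{itemize}
The \emph{cells} of coordinate $i$ are $(i,P)$ for $P\in[Q]$ and $(i,\ell',p)$ for $(\ell',p)\in\Sigma'\times[K]$. There are $d-1$ colors. For $\vec v\in V^d$ and a coloring $\chi$ of all cells, the input $\Neg(\vec v,\chi)$ sets exactly the following variables to $0$:
\begin{itemize}
\item $a^i_r$ for $r\notin A_{v_i}$;
\item $x^i_{\tau(uv_i),P,\ell,p}$ if $u\sim v_i$, $\pi_{uv_i}(\ell)$ is defined, and $\chi(i,P)\ne\chi(i,\pi_{uv_i}(\ell),p)$;
\item $y_{ij}(P,P')$ if $\chi(i,P)=\chi(j,P')$.
\end{itemize}

Suppose that $u_i\sim v_i$ for all $i$. The \emph{image} of the slot $(i,\star)$ with value $P$ is the cell $(i,P)$. The image of the slot $(i,\ell)$ with value $p$ is the cell $(i,\pi_{u_iv_i}(\ell),p)$, if this is defined. Let $\im(\omega)$ be the set of all images under $\omega$. For a set $J$ of cells and $z\in[d-1]^d$, let $J^z$ be the pattern that gives the color $z_i$ to each cell of $J$ in coordinate $i$.

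\begin{lemma}\label{lem:tests}
Always $f(\Pos(\vec u,\omega))=1$ and $f(\Neg(\vec v,\chi))=0$. Suppose that $u_i\sim v_i$ for all $i$ and that $\chi$ extends $\im(\omega)^z$. Then every variable that is $1$ in $\Pos(\vec u,\omega)$ and $0$ in $\Neg(\vec v,\chi)$ is a variable $y_{ij}(\cdot,\cdot)$ with $z_i=z_j$.
\end{lemma}
\begin{proof}
In the positive input the terminals $\omega(i,\star)$ are valid, and their classes form a clique. In the negative input $v_i$ is active and the edges of $H_{v_i}$ join cells of equal color, so each class is monochromatic. Among any $d$ classes two have the same color, and all $y$-variables between those two are $0$.

For the last claim, no $a$-variable qualifies, since $A_{u_i}\subseteq A_{v_i}$. A qualifying $x$-variable would have a type that occurs at both $u_i$ and $v_i$, that is, the type $\tau(u_iv_i)$. It would thus compare two cells of $\im(\omega)$ in coordinate $i$, but both have color $z_i$. A qualifying $y$-variable compares two cells with colors $z_i$ and $z_j$.
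\end{proof}

\subsection{The lower bound}

Put $W=bd$ and $\theta=2^{-d^2}$.

\begin{proposition}\label{prop:lower}
If $\val(G_0)\le\delta$, then every monotone circuit for $f$ has more than $d^W/2$ nodes.
\end{proposition}

Suppose a monotone circuit for $f$ has at most $d^W/2$ nodes. We attach two short lists to each node, one depending only on $\vec u$ and one depending only on $\vec v$. The word \emph{measure} refers to the uniform distribution on choices or on colorings.

\paragraph*{Pieces.}
Fix $\vec u$. We define a set $X_g$ of choices for each node $g$, in topological order. For a variable or a constant, start with the set $X$ of all $\omega$ such that $g$ is $1$ on $\Pos(\vec u,\omega)$. For an $\OR$-gate or an $\AND$-gate, start with the union or the intersection of the sets of its inputs.

While $X$ has measure at least $d^{-W}$, take a maximal set $I$ of slots for which some values $\alpha$ satisfy $\Pr_{\omega\in X}[\omega_I=\alpha]\ge d^{-6|I|}$. Remove the \emph{piece} $\cP=\{\omega\in X:\omega_I=\alpha\}$ from $X$, and call $(I,\alpha)$ its \emph{core}. Let $X_g$ be the union of the pieces obtained in this way.

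Each node discards measure less than $d^{-W}$, so the output node has at least one piece. By maximality of $I$,
\begin{equation}\label{eq:dense}
\Pr_{\omega\in\cP}[\omega_{I'}=\alpha']\le d^{-6|I'|}\qquad\text{for all $I'$ disjoint from $I$ and all $\alpha'$.}
\end{equation}
The measure of $\cP$ is at least $d^{-W-6|I|}$ and at most the product of the inverse range sizes of the slots in $I$. Since $K=d^7$ and $Q=d^{6+8b}$, a core has at most $W$ slots, and at most $d/8$ of them have the form $(i,\star)$. It follows that each piece has measure at least $d^{-7W}$, so a node has at most $d^{7W}$ pieces.

\paragraph*{Traces.}
Fix $\vec v$. Start with the set $Y$ of all colorings, and let $Y_g$ consist of those $\chi\in Y$ for which $g$ is $0$ on $\Neg(\vec v,\chi)$. Suppose that for some node $g$ and some pattern $\rho$ with $|\rho|\le W$, the members of $Y_g$ that extend $\rho$ form a nonempty set of measure at most $\theta$. Delete them from $Y$, and repeat as long as possible.

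Each of the $2^{O_b(d\log d)}$ pairs $(g,\rho)$ is used at most once, so the deleted measure is less than $(d-1)^{-W}$. Call a pattern of size at most $W$ \emph{live} at $g$ if some member of the final set $Y_g$ extends it, and \emph{dead} otherwise. The members of $Y_g$ that extend a live pattern have measure greater than $\theta$. At the output node, every pattern of size at most $W$ is live.

A \emph{killer} of a live pattern $\rho$ is a minimal pattern $T$ on other cells such that $|\rho|+|T|\le W$ and $\rho\cup T$ is dead. The \emph{traces} of $g$ are defined inductively. The empty pattern is a trace. If $\rho$ is a live trace and $T$ is a killer of $\rho$, then every extension of $\rho$ to the cells of $T$ is a trace.

\begin{lemma}
A live pattern has at most $d^{4j}$ killers of size $j$. Each node has at most $d^{6W}$ traces.
\end{lemma}
\begin{proof}
Suppose $\rho$ has more killers of size $j$. Take a maximal $T_0$ that is contained in more than $d^{4(j-|T_0|)}$ of them. Then $|T_0|<j$, so $\rho\cup T_0$ is live by the minimality of killers. For a uniformly random killer $T\supseteq T_0$ of size $j$, the pattern $T\setminus T_0$ is $d^4$-spread. Since $d^4\ge Bd\log(2W/\theta)$, Lemma~\ref{lem:spread} shows that all but a $\theta$ fraction of the colorings that extend $\rho\cup T_0$ extend a killer. Such colorings are not in $Y_g$, which contradicts liveness.

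A trace of size $j$ is described by a composition of $j$, a killer for each part, and $j$ colors. So there are at most $\sum_{j\le W}(2d^5)^j\le d^{6W}$ traces.
\end{proof}

\paragraph*{Using the soundness of the game.}
Let $u_i\sim v_i$ for all $i$. A piece and a trace \emph{match} in coordinate $i$ if the core of the piece has a slot $(i,\ell)$ and the trace has a cell $(i,\ell',p)$ with $\pi_{u_iv_i}(\ell)=\ell'$.

\begin{lemma}\label{lem:match}
There are $\vec u,\vec v$ with $u_i\sim v_i$ for all $i$ such that no piece and trace of the same node match in $d/8$ coordinates.
\end{lemma}
\begin{proof}
Let $(u_i,v_i)$ be the endpoints of independent uniform edges of $G$. Number the pieces, the traces, and the elements of cores and traces in a fixed way. A match in $d/8$ coordinates is described by a node, a set $S$ of $d/8$ coordinates, the number of a piece, the number of a trace, and two subsets of $[W]$ that select one slot and one cell for each $i\in S$. There are at most $d^W\cdot2^d\cdot d^{7W}\cdot d^{6W}\cdot4^W\le d^{15W}$ descriptions.

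Fix a description and the edges outside $S$. The labels of the selected slots depend only on $(u_i)_{i\in S}$, and the labels of the selected cells depend only on $(v_i)_{i\in S}$. Where the description does not apply, use arbitrary labels. This defines a labeling of $G^{\otimes d/8}=G_0^{\otimes td/8}$, and it satisfies the random edge whenever the described match occurs. By Theorem~\ref{thm:repetition}, some match occurs with probability at most
\[
d^{15W}(4\delta)^{td/32}=2^{15b\,td}\cdot2^{(2-500b)\,td/32}<1.\qedhere
\]
\end{proof}

Fix such $\vec u$ and $\vec v$. For a piece $\cP$, let $J_\cP$ be the set of images of the slots in its core. Then $|J_\cP|\le W$, and $J_\cP\subseteq\im(\omega)$ for all $\omega\in\cP$.

\begin{lemma}\label{lem:tree}
For each piece $\cP$ of a node $g$, a decision tree that queries at most $d/4$ of the colors $z_1,\dots,z_d$ decides whether $J_\cP^z$ is live at $g$.
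\end{lemma}
\begin{proof}
The tree maintains a trace $\rho\subseteq J_\cP^z$, which is initially empty. If $\rho$ is dead, it answers \emph{dead}. If $\rho$ is live and has no killer whose cells lie in $J_\cP$, then all its extensions to $J_\cP$ are live, and the tree answers \emph{live}. Otherwise it takes such a killer, queries $z_i$ for the coordinates of its cells, and adds these cells to $\rho$, colored according to $z$.

Every queried coordinate contains a cell of the final trace, and this cell is the image of a core slot. For at most $d/8$ coordinates this slot is $(i,\star)$. In all other queried coordinates the piece and the trace match, so there are fewer than $d/8$ of those.
\end{proof}

\begin{lemma}\label{lem:most}
If $J_\cP^z$ is live at $g$, then for more than $3/4$ of the choices $\omega\in\cP$ some $\chi\in Y_g$ extends $\im(\omega)^z$.
\end{lemma}
\begin{proof}
Suppose at least a quarter of $\cP$ fails, and let $\omega$ be a uniformly random failing choice. A cell outside $J_\cP$ can only be the image of a slot outside the core. It determines the value of that slot, and there are at most $d^2$ candidates for the slot. Distinct cells come from distinct slots. By \eqref{eq:dense}, the pattern $(\im(\omega)\setminus J_\cP)^z$ is therefore $(d^4/4)$-spread. Its size is $d^{O_b(1)}$.

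By Lemma~\ref{lem:spread}, all but a $\theta$ fraction of the colorings that extend $J_\cP^z$ extend $\im(\omega)^z$ for some failing $\omega$. None of these is in $Y_g$, which contradicts liveness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Call a path in one of the trees of Lemma~\ref{lem:tree} \emph{injective} if the colors it reads are distinct. We show by induction over the circuit that no injective path answers \emph{live}. This is a contradiction, because the output node has a piece, and the tree of that piece answers \emph{live} without any query.

Suppose an injective path $\zeta$ in the tree of a piece $\cP$ of $g$ answers \emph{live}. Then $g$ is not a constant, since the constant $0$ has no piece and the constant $1$ has no live pattern. Extend $\zeta$ to a uniformly random bijection $[d]\to[d]$. Let $i^*$ be the coordinate that receives $d$, and obtain $z\in[d-1]^d$ by recoloring $i^*$ with $1$. Then $J_\cP^z$ is live, and $z$ is injective outside $i^*$.

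Independently choose $\omega\in\cP$ uniformly, and make the following queries to $z$.
\begin{itemize}
\item If $g$ is an $\AND$-gate, then $\omega$ lies in a piece of each of its inputs. Run the trees of both pieces.
\item If $g$ is an $\OR$-gate, then $\omega$ lies in a piece of one of its inputs. Run the tree of that piece.
\item If $g$ is a variable $y_{ij}(\cdot,\cdot)$, query $z_i$ and $z_j$. For other variables query nothing.
\end{itemize}
These are at most $d/2$ queries, and $\zeta$ leaves at least $3d/4$ coordinates open. As long as $i^*$ has not been queried, it is uniform among the open coordinates not yet queried. So $i^*$ is never queried with probability at least $1/3$. By Lemma~\ref{lem:most}, with probability greater than $3/4$ some $\chi\in Y_g$ extends $\im(\omega)^z$. Fix $\omega$ and $z$ for which both events occur, and fix such a $\chi$.

If $g$ is a variable, it is $1$ on $\Pos(\vec u,\omega)$ and $0$ on $\Neg(\vec v,\chi)$. By Lemma~\ref{lem:tests} it is a variable $y_{ij}(\cdot,\cdot)$ with $z_i=z_j$. This is impossible, since $i^*\notin\{i,j\}$.

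If $g$ is a gate, then $\chi\in Y_{g'}$ for an input $g'$ whose tree we ran. Indeed, an $\AND$-gate with value $0$ has an input with value $0$, and an $\OR$-gate with value $0$ has two. Let $\cP'$ be the piece of $g'$ that contains $\omega$. The coloring $\chi$ extends $J_{\cP'}^z$, so the tree of $\cP'$ answers \emph{live} on $z$. Its path avoids $i^*$ and is thus injective, contrary to the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tables}]
Take $a$ and $s=d^{ad}$ from Proposition~\ref{prop:upper}, and choose $b=aC+1$. We have $d=O(\log m)$ and $n=(\log m)^{O(1)}$, so the circuit and the truth table can be computed in time $2^{(\log m)^{O(1)}}$. If $\varphi$ is satisfiable, Proposition~\ref{prop:upper} provides the monotone formula. Otherwise Proposition~\ref{prop:lower} and Theorem~\ref{thm:ikl} give $L_\mfu(f)=L_+(f)\ge(d^ds^C/2-1)/3>s^C$.
\end{proof}

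\section{Future directions}

For lists, Theorem~\ref{thm:lists} determines the approximability up to a factor $N^{\varepsilon}$. For truth tables two questions remain. Can the gap of Theorem~\ref{thm:tables} be obtained by a polynomial-time reduction? And is it hard to approximate $L_\mfu(f)$ within a factor $2^{\Omega(n)}$? Our construction spends at least $\log m$ address variables on each of its $d$ coordinates, which stands in the way of both.

Our hard instances also have many unstable bits. It would be interesting to know how well the smallest circuit without $k$-bit hazards, in the sense of \cite{IKL19}, can be approximated as $k$ grows.

\appendix
\section{Games of bounded degree}\label{app:degree}

We show that the games in Theorem~\ref{thm:games} can be taken to have bounded degree. The argument is the standard expander replacement, as in \cite{MR10}.

Start with soundness $\delta/2$ and put $\lambda=\delta/8$. For a suitable constant $\Delta_1$ one can construct in polynomial time, on any number of vertices, a $\Delta_1$-regular multigraph whose nontrivial normalized eigenvalues have absolute value at most $\lambda$.

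Let $x$ be a vertex of the game, and place such a graph on the set $E_x$ of its edges. Replace $x$ by copies $(x,e')$ for $e'\in E_x$. Replace each $e\in E_x$ by $\Delta_1$ edges with the same map and the same other endpoint, attached to the copies $(x,e')$ for the neighbors $e'$ of $e$. Do this for all vertices on one side. The game remains $4$-to-$1$, and a satisfiable game remains satisfiable.

Fix a labeling of the new game. Let $\alpha_\ell$ be the fraction of the copies of $x$ that have label $\ell$. Let $\beta_\ell$ be the fraction of $E_x$ that would be satisfied if $x$ had label $\ell$. Then $\sum_\ell\alpha_\ell=1$ and $\sum_\ell\beta_\ell\le4$. By the expander mixing lemma and the Cauchy--Schwarz inequality, the satisfied fraction of the new edges at the copies of $x$ is at most
\[
\sum_\ell\alpha_\ell\beta_\ell+\lambda\sum_\ell\sqrt{\alpha_\ell\beta_\ell}\le\max_\ell\beta_\ell+2\lambda.
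\]
So the value grows by at most $2\lambda$. After treating $V$ and then $U$, all degrees are at most $\Delta_1^2$, and the soundness is at most $\delta/2+4\lambda=\delta$.

{\small
\begin{thebibliography}{ALWZ21}
\bibitem[AB87]{AB87} N. Alon and R. Boppana. The monotone circuit complexity of Boolean functions. \emph{Combinatorica}, 1987.
\bibitem[ABF+08]{ABF08} M. Alekhnovich, M. Braverman, V. Feldman, A. Klivans, and T. Pitassi. The complexity of properly learning simple concept classes. \emph{J. Comput. Syst. Sci.}, 2008.
\bibitem[AK14]{AK14} P. Austrin and S. Khot. A simple deterministic reduction for the gap minimum distance of code problem. \emph{IEEE Trans. Inf. Theory}, 2014.
\bibitem[Ale03]{Ale03} M. Alekhnovich. More on average case vs approximation complexity. \emph{FOCS}, 2003.
\bibitem[ALWZ21]{ALWZ21} R. Alweiss, S. Lovett, K. Wu, and J. Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.}, 2021.
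\bibitem[BCW21]{BCW21} T. Bell, S. Chueluecha, and L. Warnke. Note on sunflowers. \emph{Discrete Math.}, 2021.
\bibitem[Bel23]{Bel23} T. Bell. The Park--Pham theorem with optimal convergence rate. \emph{Electron. J. Combin.}, 2023.
\bibitem[Ber82]{Ber82} S. Berkowitz. On some relationships between monotone and non-monotone circuit complexity. Technical report, University of Toronto, 1982.
\bibitem[BIOW20]{BIOW20} O. Barta, Y. Ishai, R. Ostrovsky, and D. Wu. On succinct arguments and witness encryption from groups. \emph{CRYPTO}, 2020.
\bibitem[CKR22]{CKR22} B. Cavalar, M. Kumar, and B. Rossman. Monotone circuit lower bounds from robust sunflowers. \emph{Algorithmica}, 2022.
\bibitem[CRGS26]{CRGS26} B. Cavalar, S. F. de Rezende, M. Gray, and R. Santhanam. ETH-hardness of learning monotone circuits and approximating their size. arXiv:2607.12331, 2026.
\bibitem[CW12]{CW12} Q. Cheng and D. Wan. A deterministic reduction for the gap minimum distance problem. \emph{IEEE Trans. Inf. Theory}, 2012.
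\bibitem[DMS03]{DMS03} I. Dumer, D. Micciancio, and M. Sudan. Hardness of approximating the minimum distance of a linear code. \emph{IEEE Trans. Inf. Theory}, 2003.
\bibitem[DS14]{DS14} I. Dinur and D. Steurer. Analytical approach to parallel repetition. \emph{STOC}, 2014.
\bibitem[FMW26]{FMW26} Y. Fei, D. Minzer, and S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378, 2026.
\bibitem[GGKS20]{GGKS20} A. Garg, M. G\"o\"os, P. Kamath, and D. Sokolov. Monotone circuit lower bounds from resolution. \emph{Theory Comput.}, 2020.
\bibitem[GPW20]{GPW20} M. G\"o\"os, T. Pitassi, and T. Watson. Query-to-communication lifting for BPP. \emph{SIAM J. Comput.}, 2020.
\bibitem[Hir22]{Hir22} S. Hirahara. NP-hardness of learning programs and partial MCSP. \emph{FOCS}, 2022.
\bibitem[Huf57]{Huf57} D. A. Huffman. The design and use of hazard-free switching networks. \emph{J. ACM}, 1957.
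\bibitem[IKL+19]{IKL19} C. Ikenmeyer, B. Komarath, C. Lenzen, V. Lysikov, A. Mokhov, and K. Sreenivasaiah. On the complexity of hazard-free circuits. \emph{J. ACM}, 2019. arXiv:1711.01904.
\bibitem[IKS23]{IKS23} C. Ikenmeyer, B. Komarath, and N. Saurabh. Karchmer--Wigderson games for hazard-free computation. \emph{ITCS}, 2023.
\bibitem[Ila20]{Ila20} R. Ilango. Constant depth formula and partial function versions of MCSP are hard. \emph{FOCS}, 2020.
\bibitem[Ila21]{Ila21} R. Ilango. The minimum formula size problem is (ETH) hard. \emph{FOCS}, 2021.
\bibitem[ILO20]{ILO20} R. Ilango, B. Loff, and I. C. Oliveira. NP-hardness of circuit minimization for multi-output functions. \emph{CCC}, 2020.
\bibitem[Juk21]{Juk21} S. Jukna. Notes on hazard-free circuits. \emph{SIAM J. Discrete Math.}, 2021.
\bibitem[KC00]{KC00} V. Kabanets and J.-Y. Cai. Circuit minimization problem. \emph{STOC}, 2000.
\bibitem[KS64]{KS64} W. Kautz and R. Singleton. Nonrandom binary superimposed codes. \emph{IEEE Trans. Inf. Theory}, 1964.
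\bibitem[KS20]{KS20} B. Komarath and N. Saurabh. On the complexity of detecting hazards. \emph{Inf. Process. Lett.}, 2020.
\bibitem[LMM+22]{LMM22} S. Lovett, R. Meka, I. Mertz, T. Pitassi, and J. Zhang. Lifting with sunflowers. \emph{ITCS}, 2022.
\bibitem[LS24]{LS24} L. London Arazi and A. Shpilka. On the complexity of hazard-free formulas. arXiv:2411.09026, 2024.
\bibitem[Mas79]{Mas79} W. Masek. Some NP-complete set covering problems. Manuscript, 1979.
\bibitem[MR10]{MR10} D. Moshkovitz and R. Raz. Two-query PCP with subconstant error. \emph{J. ACM}, 2010.
\bibitem[ND95]{ND95} S. Nowick and D. Dill. Exact two-level minimization of hazard-free logic with multiple-input changes. \emph{IEEE Trans. CAD}, 1995.
\bibitem[OAI26]{OAI26} OpenAI. Perfect completeness for 2-to-1 games. Preprint, github.com/openai/math, 2026.
\bibitem[PW93]{PW93} L. Pitt and M. Warmuth. The minimum consistent DFA problem cannot be approximated within any polynomial. \emph{J. ACM}, 1993.
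\bibitem[Rao20]{Rao20} A. Rao. Coding for sunflowers. \emph{Discrete Analysis}, 2020.
\bibitem[Raz85]{Raz85} A. Razborov. Lower bounds on the monotone complexity of some Boolean functions. \emph{Dokl. Akad. Nauk SSSR}, 1985.
\bibitem[RR97]{RR97} A. Razborov and S. Rudich. Natural proofs. \emph{J. Comput. Syst. Sci.}, 1997.
\bibitem[Tar88]{Tar88} \'E. Tardos. The gap between monotone and non-monotone circuit complexity is exponential. \emph{Combinatorica}, 1988.
\end{thebibliography}}

\end{document}
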